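# Conic Fourier multipliers in every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Write $T_mf=(m\hat f)^\vee$, and $T_\Gamma$ when $m=1_\Gamma$. For $\Omega\subset\mathbb R^n\setminus\{0\}$, $n\ge2$, let
$$M_\Omega f(x)=\sup_{\omega\in\Omega}\sup_{R>0}\frac1{2R}\int_{-R}^R|f(x-t\omega)|\,dt .$$
If $\Omega$ is uncountable, bounds for $M_\Omega$ are meant uniformly over finite subsets. For $\Theta\subset\mathbb S^1$ put
$$\Gamma_\Theta=\{\xi\in\mathbb R^3:\ \theta\cdot(\xi_1,\xi_2)\le|\xi_3|\text{ for all }\theta\in\Theta\}.$$

### Previous results

Córdoba and Rogers [CR] proved that $T_{\Gamma_\Theta}$ is bounded on $L^p(\mathbb R^3)$, $1<p<\infty$, if $\Theta$ is lacunary of finite order. In the spirit of Córdoba and R. Fefferman [CF], they control it by maximal operators, along the normals of the cone and along auxiliary directions. In higher dimensions they treat polytopes whose normals have an exact product structure. I know of no later extension to general cones. Maximal singular integrals along lacunary directions in $\mathbb R^n$ are treated in [ADP].

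In the plane, $M_\Omega$ is bounded exactly when $\Omega$ is lacunary of finite order. Sufficiency is due to Sjögren and Sjölin [SS]. Necessity was asserted by Bateman [B]. After a gap was found in [HRS], a corrected version was proved by Kroc, Lee and Pramanik [KLP].

For $n\ge3$, Parcet and Rogers [PR] defined lacunarity by iterated dissection and proved it sufficient. They asked whether it is necessary, and whether boundedness depends on $p$. Necessary conditions in terms of planar projections appear in [PR] and in the preprint [KP], which also proposes a characterization in such terms.

### Results

We use a linearly invariant form of the definition in [PR]. For linear functionals $\lambda,\lambda'$ and $k\in\mathbb Z$, define the *segment*
$$\Omega(\lambda,\lambda',k)=\{\omega\in\Omega:\ 2^{k-1}|\lambda(\omega)|<|\lambda'(\omega)|\le2^k|\lambda(\omega)|\}.$$

**Definition.** Let $\mathcal L(0,b)=\{\emptyset\}$. We say $\Omega\in\mathcal L(K,b)$ if there is a basis $\lambda_1,\dots,\lambda_n$ of $(\mathbb R^n)^*$ such that every segment $\Omega(\lambda_i,\lambda_j,k)$, $i<j$, is a union of at most $b$ sets in $\mathcal L(K-1,b)$. A set is *lacunary* if it lies in some $\mathcal L(K,b)$.

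These classes increase with $K$ and $b$ and are closed under taking subsets. Finite unions of lacunary sets are lacunary. A lacunary set lies in countably many lines through the origin.

A *weight* is a locally integrable function that is positive a.e. We write $w\in A_2^\Omega$ if, for each $\omega\in\Omega$, the restriction of $w$ to almost every line parallel to $\omega$ lies in $A_2(\mathbb R)$, with a constant independent of $\omega$ and of the line. Call $(p,r)$ *admissible* if $1<p,r<\infty$ and $|1/p-1/r|<1/2$.

**Theorem A.** Suppose $M_\Omega$ is bounded on $L^q(\mathbb R^n)$ for one $q<\infty$. Let $|m|\le1$, with $m$ measurable for the $\sigma$-algebra generated by the half-spaces $\{\omega\cdot\xi>0\}$, $\omega\in\Omega$. Then, uniformly in $m$:

1. $T_m$ is bounded on $L^p(\mathbb R^n)$ for all $1<p<\infty$, and on $L^p(\ell^r)$ for all admissible $(p,r)$.
2. $T_m$ is bounded on $L^2(w)$ for every $w\in A_2^\Omega$.
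3. For some $C$ and $N$ and all weights $w$, we have $\int|T_mf|^2w\le C\int|f|^2M_\Omega^Nw$.

**Corollary.** Let $\Gamma\subset\mathbb R^n$ be a closed convex cone with nonempty interior. Let $\Omega$ be its set of outer unit normals at boundary points having a unique supporting hyperplane. Suppose $M_\Omega$ is bounded on one $L^q$, $q<\infty$. Then $T_\Gamma$ is bounded on $L^p$ for all $1<p<\infty$, and it is bounded on $L^2(w)$ if and only if $w\in A_2^\Omega$.

The proof rests on the following theorem, which answers the questions of [PR] for the definition above. Trees are defined in Section 2.

**Theorem B.** For $\Omega\subset\mathbb R^n\setminus\{0\}$ the following are equivalent.

- (a) $\Omega$ is lacunary.
- (b) $M_\Omega$ is bounded on $L^p$ for every $p>1$.
- (c) For some $\alpha\in(0,1)$ and $C$, we have $|\{M_\Omega1_E>\alpha\}|\le C|E|$ for all Borel sets $E$.
- (d) For some $D$ and $\eta>0$, $\Omega$ contains no $2$-tree of depth $D$ and accuracy $\eta$.

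All the implications are quantitative. Section 7 shows that uniform lacunarity of all planar projections gives no bound for $M_\Omega$.

We also prove converses for multipliers. For bounded $S\subset\mathbb R$ let
$$\Gamma_S^N=\Big\{\xi\in\mathbb R^{N+1}:\ \sum_{j=0}^N\xi_js^j\ge0\text{ for all }s\in S\Big\}.$$

**Theorem C.**

1. For $\Theta\subset\mathbb S^1$ the following are equivalent: $\Theta$ is lacunary; $T_{\Gamma_\Theta}$ is bounded on $L^p(\ell^r)$ for all admissible $(p,r)$; $T_{\Gamma_\Theta}$ is bounded on $L^3(\ell^{3/2})$. In that case it is bounded on $L^2(w)$ if and only if $w\in A_2^{\Theta\times\{\pm1\}}$.
2. For $N\ge8$ the following are equivalent: $\{(1,s):s\in S\}$ is lacunary; $T_{\Gamma_S^N}$ is bounded on $L^p$ for all $1<p<\infty$; $T_{\Gamma_S^N}$ is bounded on $L^3$.

The sets considered in [CR] are lacunary in our sense, by [SS] and Theorem B. So their theorem extends to all convex cones, in all dimensions, whose normals have a bounded maximal operator. Even for their cones, the converse and the description of the weights are new, and the auxiliary directions are removed. I do not decide whether *scalar* $L^p$ bounds for $T_{\Gamma_\Theta}$ force $\Theta$ to be lacunary.

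## 2. Trees and random lines

Fix $P\ge2$ and consider words in the alphabet $\{0,\dots,P-1\}$. Write $\tau\le k$ if $\tau$ is an initial part of $k$.

A *$P$-tree of depth $D\ge0$ and accuracy $\eta$* in $\Omega$ consists of:

- a linear functional $\mu$, the *denominator*;
- vectors $\omega_k\in\Omega$ with $\mu(\omega_k)\ne0$, indexed by the words $k$ of length $D$;
- linear functionals $\varphi_\tau=(\varphi_{\tau,0},\dots,\varphi_{\tau,P-1})$ for each word $\tau$ of length less than $D$.

We require
$$\sum_j\varphi_{\tau,j}=\mu,\qquad\Big|\frac{\varphi_{\tau,j}(\omega_k)}{\mu(\omega_k)}-\delta_{ij}\Big|\le\eta\quad\text{whenever }\tau i\le k.$$
The functionals may change from node to node, but the denominator may not. Given a tree, we use linear coordinates $x=(t,z)$ with $t=\mu(x)$, and put $v_k=\omega_k/\mu(\omega_k)=(1,a_k)$.

The use of splitting trees and critical branching goes back to [BK, B]. The sets $X_i$ below come from the folklore modular strategy for hat guessing.

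**Lemma 1.** Let $P$ be prime and $D\ge1$. There is $\eta=\eta(P,D)>0$ with the following property. For every $P$-tree of depth $D$ and accuracy $\eta$ there are random Borel sets $U_k$, each a union of lines parallel to $v_k$, such that $Z=\sum_k1_{U_k}$ satisfies
$$\mathbb P(Z(t,z)>0)\approx(1+D|t|^{P-1})^{-1},\qquad\mathbb E\,Z(t,z)^\gamma\approx(1+D|t|^{P-1})^{\gamma-1}$$
for $|t|\le1$, all $z$, and $1<\gamma\le2$. The constants depend only on $P$.

*Proof.* In $G=(\mathbb R/P\mathbb Z)^P$, with coordinates $y_0,\dots,y_{P-1}$, let
$$X_i=\Big\{y:\ \sum_j(j-i)\lfloor y_j\rfloor\equiv0\pmod P\Big\}.$$
Membership in $X_i$ does not depend on $y_i$. Choose $\theta_\tau$ independently and uniformly from the subgroup $\{\sum y_j=0\}$ of $G$, and set
$$U_k=\{x:\ \varphi_\tau(x-\mu(x)v_k)+\theta_\tau\in X_i\text{ whenever }\tau i\le k\}.$$

Fix $x=(t,z)$ with $|t|\le1$. The points $y^\tau=\varphi_\tau(x)+\theta_\tau$ are independent and uniform on $\{\sum y_j=t\}$. Let $Z_0$ count the words $k$ such that $y^\tau\in X_i$ whenever $\tau i\le k$.

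If $\tau i\le k$ and $j\ne i$, then $|t\varphi_{\tau,j}(v_k)|\le\eta$. So $Z(x)=Z_0$ unless some coordinate of some $y^\tau$ is within $\eta$ of an integer. That event has probability at most $2\eta P^{D+1}$. Since $Z,Z_0\le P^D$, it suffices to prove the estimates for $Z_0$ and then take $\eta$ small.

The variable $Z_0$ is the size of generation $D$ of a Galton–Watson process. Its offspring number is $\#\{i:y\in X_i\}$, where $y_1,\dots,y_{P-1}$ are independent and uniform and $y_0=t-\sum_{j\ge1}y_j$.

Let $F$ be the sum of the fractional parts of $y_1,\dots,y_{P-1}$. Then $y\in X_i$ means
$$\sum_{j\ge1}j\lfloor y_j\rfloor\equiv i\lfloor t-F\rfloor\pmod P.$$
The left side is uniform modulo $P$ and independent of $F$. Up to null sets, $\lfloor t-F\rfloor\equiv0$ means $F<t$ if $t\ge0$, and $F>P-1-|t|$ if $t<0$. Either way it has probability $\beta=|t|^{P-1}/(P-1)!$.

Since $P$ is prime, the offspring number is $1$ with probability $1-\beta$, is $P$ with probability $\beta/P$, and is $0$ otherwise. Hence
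$$\mathbb EZ_0=1,\qquad\mathbb EZ_0^2=1+D(P-1)\beta.$$
The probability $s_j$ of surviving $j$ generations satisfies
$$s_{j+1}=(1-\beta)s_j+\tfrac\beta P\big(1-(1-s_j)^P\big)\le s_j-\tfrac\beta2s_j^2 .$$
Thus $1/s_D\ge1+D\beta/2$. By Cauchy–Schwarz, $s_D\ge1/\mathbb EZ_0^2$. Finally, Hölder's inequality gives $s_D^{1-\gamma}\le\mathbb EZ_0^\gamma\le(\mathbb EZ_0^2)^{\gamma-1}$. ∎

## 3. Proof of Theorem B

**(a)⇒(b).** Theorem A of [PR] gives the following. If no vector of $\Omega$ has a zero coordinate and $p>1$, then $\|M_\Omega\|_{p\to p}$ is at most $C_{n,p}$ times the supremum of the corresponding norms for the segments in the standard basis.

These norms are invariant under linear changes of variable, so any basis may be used. For general $\Omega$, split it into at most $2^n$ parts according to which coordinates vanish. Apply the result in each coordinate subspace (the Hardy–Littlewood theorem in dimension one) and use Fubini's theorem. Now induct on $K$.

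**(b)⇒(c)** is Chebyshev's inequality.

**(c)⇒(d).** Fix $\kappa>0$ with $1-2\kappa>\alpha$. Suppose $\Omega$ contains a $2$-tree of depth $D$ and accuracy $\eta(2,D)$. With $Z$ from Lemma 1, put
$$E=\{Z>0,\ \kappa\le|t|\le1,\ |z|\le R+\max_k|a_k|\},\qquad E^*=\{Z>0,\ |t|<\kappa,\ |z|\le R\}.$$
If $x\in E^*\cap U_k$, then $x+sv_k\in E$ whenever $|s|\le1/2$ and $|t+s|\ge\kappa$. Hence $M_\Omega1_E\ge1-2\kappa$ on $E^*$, and so $|E^*|\le C|E|$. Take expectations, divide by $R^{n-1}$, and let $R\to\infty$:
$$\int_0^\kappa\frac{dt}{1+Dt}\lesssim C\int_\kappa^1\frac{dt}{1+Dt}.$$
Thus $\log(1+\kappa D)\lesssim C\log(1/\kappa)$, which fails for large $D$.

**(d)⇒(a).** We may assume $\eta\le1$. For $A\subset\Omega$, let $r_\mu(A)$ be the largest depth of a $2$-tree in $A$ with accuracy $\eta$ and denominator $\mu$. Put $r_\mu(A)=-1$ if $\mu$ vanishes on $A$. Then $r_\mu$ is monotone in $A$ and takes values in $\{-1,\dots,D-1\}$.

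Trees can be joined. Suppose $A_0,A_1\subset A\cap\{\mu\ne0\}$ are nonempty, and a functional $\varphi$ satisfies $|\varphi/\mu-i|\le\eta$ on $A_i$. Placing $(\mu-\varphi,\varphi)$ at the root gives
$$r_\mu(A)\ge1+\min\big(r_\mu(A_0),r_\mu(A_1)\big).\tag{1}$$

Given $A$ and independent functionals $\lambda_1,\dots,\lambda_s$, call $B\subset A$ *$j$-deficient* if $r_{\lambda_l}(B)<r_{\lambda_l}(A)$ for some $l\le j$. Subsets of $j$-deficient sets are $j$-deficient.

Fix an integer $L\ge n/\eta$ and define
$$b_1=1,\qquad b_s'=n^2\lceil2\log_2L+2\rceil b_s+n!,\qquad b_{s+1}=2Lb_s'.$$
Call the list $\lambda_1,\dots,\lambda_s$ *adapted to $A$* if, for all $i<j\le s$, every segment $A(\lambda_i,\lambda_j,k)$ is a union of at most $b_j$ sets that are $(j-1)$-deficient. Any single nonzero functional is adapted.

**Lemma 2.** An adapted list of length $s<n$ extends to an adapted list of length $s+1$.

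*Proof.* Here "deficient" means $s$-deficient. Fix $\lambda^0$ outside the span of the list. For $c\in\mathbb R^s$ put $\lambda^c=\lambda^0+\sum c_l\lambda_l$. For $i\le s$ and $\rho>0$ let
$$B(c,i,\rho)=\{\omega\in A:\ \lambda_i(\omega)\ne0,\ |\lambda^c(\omega)|\le\rho|\lambda_i(\omega)|\}.$$
Call this set *heavy* if it is not a union of at most $b_s'$ deficient sets.

*Claim: if $B=B(c,i,\rho)$ and $B'=B(c',i,\rho')$ are heavy, then $|c_i-c_i'|\le L(\rho+\rho')$.*

Suppose not. Put $u=c'-c$ and $t_l=|u_l\lambda_l|$, a function on $A$. The points where two nonzero terms $t_h,t_l$, $h\ne l$, have ratio in $[1/L,L]$ lie in at most $n^2\lceil2\log_2L+2\rceil$ segments. At every other point there is a linear order $\prec$ on $\{1,\dots,s\}$ such that
$$h\prec l\ \Longrightarrow\ t_h\le t_l/L.\tag{2}$$
There are at most $n!$ orders. So $B$ has a nonempty, nondeficient subset $A_0$ on which (2) holds for one order $\prec$. Likewise $B'$ has such a subset $A_1$, with an order $\prec'$.

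Let $l$ be the $\prec$-largest index satisfying $l\succeq'i$. Then $l\succeq i$. Moreover, every $h\succ l$ satisfies $h\prec'i\preceq'l$. Since $|u_i|>L(\rho+\rho')$, we have
$$t_l\ge t_i>L|\lambda^c|\ \text{ on }A_0,\qquad t_l\ge t_i>L|\lambda^{c'}|\ \text{ on }A_1.$$
Consider
$$\psi=\lambda^c+\sum_{h\prec l}u_h\lambda_h=\lambda^{c'}-u_l\lambda_l-\sum_{h\succ l}u_h\lambda_h .$$
The first expression gives $|\psi|\le\eta t_l$ on $A_0$. The second gives $|\psi+u_l\lambda_l|\le\eta t_l$ on $A_1$. So (1) applies with $\mu=\lambda_l$ and $\varphi=-\psi/u_l$. Neither set is deficient, so $r_{\lambda_l}(A)\ge1+r_{\lambda_l}(A)$. This contradiction proves the claim.

For fixed $i$, the compact intervals $[c_i-L\rho,c_i+L\rho]$ arising from heavy sets therefore intersect pairwise. Let $c_i^*$ be a common point, chosen arbitrarily if there are no heavy sets. Put $\lambda_{s+1}=\lambda^{c^*}$.

On $A(\lambda_i,\lambda_{s+1},k)$, the values of $\lambda_{s+1}/\lambda_i$ are covered by $2L$ intervals $[a-\rho,a+\rho]$ with $\rho=2^{k-2}/L$ and $|a|\ge2^{k-1}>L\rho$. The segment is thus covered by $2L$ sets $B(c^*-ae_i,i,\rho)$. By the choice of $c_i^*$, none of them is heavy. ∎

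By Lemma 2, every $A\subset\Omega$ has an adapted basis. Its *signature* is
$$(r_{\lambda_1}(A),\dots,r_{\lambda_{n-1}}(A))\in\{-1,\dots,D-1\}^{n-1}.$$
We show by induction that $A\in\mathcal L(K,b_n)$ if $A$ has an adapted basis whose signature is the $K$-th in lexicographic order.

Each segment of $A$ is a union of at most $b_n$ sets $B$ that are $(n-1)$-deficient. If $K=1$ there are no such sets, so all segments are empty. Otherwise, given $B$, let $l\le n-1$ be least with $r_{\lambda_l}(B)<r_{\lambda_l}(A)$. The first $l-1$ ranks of $A$ and $B$ agree, so $\lambda_1,\dots,\lambda_l$ is adapted to $B$. Extend it by Lemma 2 to a basis adapted to $B$. The resulting signature is lexicographically smaller, so $B\in\mathcal L(K-1,b_n)$.

Hence $\Omega\in\mathcal L((D+1)^{n-1},b_n)$, and Theorem B is proved. ∎

## 4. Locating a frequency with boundedly many queries

The bases that occur in a dissection of $\Omega$ need not together form a lacunary set. We therefore construct a Littlewood–Paley decomposition that uses only directions from $\Omega$. We describe it in the language of point location in hyperplane arrangements (compare [KLMZ]).

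Let $\varepsilon=1/(20n)$, and let $\mathcal I$ be the family of intervals $\pm[(1+\varepsilon)^k,(1+\varepsilon)^{k+1})$, $k\in\mathbb Z$. Let $\Omega$ be finite and nonempty, and put $X=\mathbb R^n\setminus\bigcup_{\omega\in\Omega}\omega^\perp$.

For an unknown $\xi\in X$, the *query* $\omega\in\Omega$ returns the interval of $\mathcal I$ containing $\omega\cdot\xi$. A *strategy* chooses each query from the earlier answers. Its *cells* are the sets of $\xi\in X$ that give the same sequence of answers.

**Lemma 3.** Given $A\subset\Omega$ and a basis $\lambda_1,\dots,\lambda_n$, there is a strategy with $O_n(1)$ queries with the following property. For each cell $C$, the vectors $\omega\in A$ for which $\operatorname{sgn}(\omega\cdot\xi)$ is not constant on $C$ lie in $O_n(1)$ segments.

*Proof.* Write $\omega_j=\lambda_j(\omega)$ and use dual coordinates for $\xi$, so that $\omega\cdot\xi=\sum\omega_j\xi_j$. Call $\omega,\omega'$ *close* if, for some $j\ne l$, we have $\omega_j\omega_l\omega_j'\omega_l'\ne0$ and the numbers $|\omega_j/\omega_l|$ and $|\omega_j'/\omega_l'|$ differ by a factor of at most $4n^2$. The vectors close to a given one lie in $O_n(1)$ segments.

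*The strategy.* There are $n^2+1$ rounds. In a given round, let $F$ be the set of vectors queried in earlier rounds. Let $A_F$ be the set of vectors of $A$ that are close to no member of $F$.

A *guess* is a set $J\subset\{1,\dots,n\}$ together with vectors $\omega^{(j)}\in F$, $j\in J$, such that $\omega^{(j)}_j\ne0$. Given a guess, let $I_j$ be the answer to the query $\omega^{(j)}$, and put
$$\alpha_j=\operatorname{dist}(0,I_j)/|\omega^{(j)}_j|,\qquad\nu(\omega)=\max_{j\in J}\alpha_j|\omega_j|,$$
with $\nu=0$ if $J=\emptyset$. For every guess, do the following.

- If $\nu$ vanishes at some vector of $A_F$, query one such vector.
- Otherwise query vectors $\omega^1,\dots,\omega^q\in A_F$, $0\le q\le n$, such that each $\omega/\nu(\omega)$, $\omega\in A_F$, is a linear combination of the $\omega^h/\nu(\omega^h)$ with coefficients in $[-1,1]$. By Cramer's rule, a basis of $\operatorname{span}A_F$ of maximal volume among these normalized vectors will do.

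A round has at most $(|F|+1)^n$ guesses, so the total number of queries is $O_n(1)$.

*Analysis.* Fix a cell $C$ and $\xi\in C$. Say that $\omega$ has *type $j$* if $|\omega_j\xi_j|\ge2n|\omega_l\xi_l|$ for all $l\ne j$. In that case
$$0<\tfrac12|\omega_j\xi_j|\le|\omega\cdot\xi|\le\tfrac32|\omega_j\xi_j|.\tag{3}$$
Say that $\omega$ has *pair type $\{j,l\}$* if $|\omega_j\xi_j|$ and $|\omega_l\xi_l|$ are nonzero and differ by a factor of at most $2n$. Every vector of $A$ has at least one type. Vectors with a common pair type are close.

There are at most $n^2$ types. So in some round, every type of every queried vector already occurs in $F$. The vectors queried in that round lie in $A_F$, so they have no pair type. Each of them therefore has a type in
$$J=\{j:\text{ some vector of }F\text{ has type }j\}.$$

Consider the guess with this $J$ and with $\omega^{(j)}$ of type $j$. By (3), $\frac14|\xi_j|\le\alpha_j\le\frac32|\xi_j|$ for $j\in J$. A vector with a type in $J$ has $\nu>0$, so the second alternative was used for this guess. By (3) again, $|\omega^h\cdot\xi|\le6\nu(\omega^h)$.

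If $\zeta\in C$, then $|\omega^h\cdot(\zeta-\xi)|\le\varepsilon|\omega^h\cdot\xi|$. Hence
$$|\omega\cdot(\zeta-\xi)|\le6n\varepsilon\,\nu(\omega)<\tfrac13\nu(\omega)\qquad(\omega\in A_F).$$
If $\omega\in A_F$ has no pair type, then $|\omega\cdot\xi|\ge\frac12\max_j|\omega_j\xi_j|\ge\frac13\nu(\omega)$. Its sign is thus constant on $C$. The remaining vectors have a pair type or lie outside $A_F$, and these lie in $O_n(1)$ segments. ∎

**Proposition 4.** If $\Omega\in\mathcal L(K,b)$ is finite and nonempty, there is a strategy with exactly $Q=Q(n,K,b)$ queries such that every $\operatorname{sgn}(\omega\cdot\xi)$, $\omega\in\Omega$, is constant on each cell.

*Proof.* We determine the signs for subsets $A\in\mathcal L(K,b)$ of $\Omega$ by induction on $K$. The case $K=0$ is empty. For $K\ge1$, apply Lemma 3 with the basis from the definition. On each cell, the undetermined vectors lie in $O_n(b)$ sets of $\mathcal L(K-1,b)$. Run the strategies for these sets one after another. Repeat queries if necessary to make the length constant. ∎

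## 5. Proof of Theorem A and the Corollary

Boundedness of $M_\Omega$ on $L^q$ implies condition (c). By Theorem B, $\Omega\in\mathcal L(K,b)$ for some $K,b$, and $M_\Omega$ is bounded on all $L^p$, $p>1$.

Only countably many half-spaces occur. By martingale convergence for the Gaussian measure, $m$ is an a.e. limit of functions bounded by $1$ that depend on finitely many half-spaces. The corresponding operators converge strongly on $L^2$. By Fatou's lemma, it suffices to prove uniform estimates for finite subsets of $\Omega$. So assume $\Omega$ is finite.

Let $\mathcal C_j$ be the family of cells after $j$ queries in Proposition 4. Then $\mathcal C_0=\{X\}$, and $m$ is constant on each cell of $\mathcal C_Q$. The family $\mathcal C_{j+1}$ arises by cutting each $C\in\mathcal C_j$ into the sets $C\cap\{\omega_C\cdot\xi\in I\}$, $I\in\mathcal I$, for some $\omega_C\in\Omega$.

Write $T_{\omega,I}$ for the operator with symbol $1_I(\omega\cdot\xi)$. One-dimensional inequalities for $T_I$ pass to $T_{\omega,I}$ by Fubini's theorem.

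**Part 2.** Kurtz [K] proved that $\sum_I\int|T_Ig|^2w\approx\int|g|^2w$ for $w\in A_2(\mathbb R)$. The constants depend only on $\varepsilon$ and a bound for the $A_2$ constant. Apply this to each $T_Cf$ in the direction $\omega_C$, through $Q$ levels. For $w\in A_2^\Omega$ we obtain
$$\int|f|^2w\approx\sum_{C\in\mathcal C_Q}\int|T_Cf|^2w.$$
Since $|T_CT_mf|\le|T_Cf|$ for $C\in\mathcal C_Q$, part 2 follows.

**Part 3.** Wilson [W] and Pérez [P] proved $\int|Ug|^2w\lesssim\int|g|^2M^3w$ for Calderón–Zygmund convolution operators $U$ on $\mathbb R$, where $M$ is the Hardy–Littlewood operator. Arguing as in [CR], we deduce
$$\sum_I\int|T_Ig|^2w\lesssim\int|g|^2M^6w,\qquad\int|g|^2w\lesssim\sum_I\int|T_Ig|^2M^3w.\tag{4}$$

To see this, let $\psi_I$ be dilates and reflections of one smooth bump, with $\psi_I=1$ on $I$ and $\psi_I=0$ outside $I$ and its two neighbours. The sums $\sum\sigma_IT_{\psi_I}$ with $|\sigma_I|\le1$ are uniformly Calderón–Zygmund. Averaging over signs gives $\sum\int|T_{\psi_I}g|^2w\lesssim\int|g|^2M^3w$. Now $T_I=T_IT_{\psi_I}$, and $T_I$ is a combination of two modulated Hilbert transforms. This gives the first inequality.

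For the second, split $\mathcal I$ into two classes, neither containing a pair of neighbours. Within a class, $\sum T_Ig=(\sum\sigma_IT_{\psi_I})(\sum\sigma_IT_Ig)$ for all signs $\sigma_I$. Apply the Wilson–Pérez inequality and average.

Use the second inequality in (4) through $Q$ levels, then $|T_CT_mf|\le|T_Cf|$, then the first inequality through $Q$ levels. This gives part 3 with $N=9Q$.

**Part 1.** For any $\omega_j\in\Omega$ and signs $\sigma_{j,I}$, put $V_j=\sum_I\sigma_{j,I}T_{\omega_j,I}$ and $\mathbf V(f_j)=(V_jf_j)$.

We first show that $\mathbf V$ is uniformly bounded on $L^p(\ell^s)$ for all $1<p,s<\infty$. By the weighted Marcinkiewicz theorem [K], $\sum\sigma_IT_I$ is bounded on $L^s(w)$ for $w\in A_s(\mathbb R)$, uniformly in the signs. This settles $p=s$.

For $p>s$, take a positive $u\in L^{(p/s)'}$. Let $A$ be the norm of $M_\Omega$ on that space, and form Rubio de Francia's weight $w=\sum_{k\ge0}(2A)^{-k}M_\Omega^ku$. Then $u\le w$, $\|w\|_{(p/s)'}\le2\|u\|_{(p/s)'}$ and $M_\Omega w\le2Aw$. So $w$ is uniformly $A_1$ along the directions of $\Omega$, and
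$$\sum_j\int|V_jf_j|^su\lesssim\sum_j\int|f_j|^sw.$$
Hölder's inequality finishes this case. The case $p<s$ follows by duality.

Consequently $\mathbf V$, acting in the index $j$, is bounded on $L^p(\ell^r(\ell^s_j))$ when $p=r$ and when $r=s$. In the open unit cube with coordinates $(1/p,1/r,1/s)$, the convex hull of these two planar sections contains the region $0<1/p-1/r+1/s<1$. By complex interpolation, $\mathbf V$ is bounded on $L^p(\ell^r(\ell^2))$ for admissible $(p,r)$.

Let $Y=L^p(\ell^r)$. By density we may work with finite sequences of Schwartz functions whose Fourier transforms have compact support in $X$. All sums below are then finite. Since $\mathbf V^2$ is the identity, averaging over signs with the Khintchine–Kahane inequality gives
$$\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_Y\approx\Big\|\Big(\sum_{j,I}|T_{\omega_j,I}f_j|^2\Big)^{1/2}\Big\|_Y .$$
Iterating $Q$ times gives $\|f\|_Y\approx\|(\sum_{C\in\mathcal C_Q}|T_Cf|^2)^{1/2}\|_Y$. Part 1 follows, and $r=p$ gives the scalar case. ∎

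**Proof of the Corollary.** The cone $\Gamma$ is the intersection of the half-spaces $\{\omega\cdot\xi\le0\}$, $\omega\in\Omega$ [R, Theorem 18.8]. By Theorem B, $\Omega$ is countable, so Theorem A applies.

For the necessity of $A_2^\Omega$ we use Meyer's argument from [F]. Call $\omega$ a *regular normal* of a set $\Gamma$ if, for some $\xi^\omega$,
$$1_\Gamma(\xi+R\xi^\omega)\to1_{\{\omega\cdot\xi<0\}}\quad\text{a.e. as }R\to\infty.\tag{5}$$
Each $\omega\in\Omega$ is a regular normal, with $\xi^\omega$ the corresponding boundary point.

Modulations are isometries of $L^2(w)$. So (5) and Fatou's lemma transfer a bound for $T_\Gamma$ to the half-space projections, and hence to the directional Hilbert transforms $H_\omega$, uniformly in $\omega$. Testing on functions $g(t)1_B(z)$, with $t$ the variable along $\omega$, gives the weighted bound for the Hilbert transform on almost every line. By [HMW], this implies the $A_2$ condition on those lines, uniformly. ∎

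## 6. Proof of Theorem C

**Proposition 5.** Let $(P,r)$ be $(3,3/2)$ or $(5,2)$. If the regular normals of $\Gamma$ contain $P$-trees of every depth and accuracy, then $T_\Gamma$ is unbounded on $L^3(\ell^r)$.

*Proof.* Suppose it is bounded. Modulating each component separately and using (5), we get
$$\|(H_{\omega_k}f_k)\|_{L^3(\ell^r)}\le C\|(f_k)\|_{L^3(\ell^r)}$$
for all finite families of regular normals.

Take a tree of depth $D$ and sets $U_k$ as in Lemma 1. For a bounded $g$ supported in $[0,1]$, put
$$f_k(t,z)=g(t)\,1_{U_k}(t,z)\,1_{\{|z-ta_k|\le R\}}.$$
The last two factors are constant along $v_k$. So $H_{\omega_k}$ simply replaces $g$ by $\pm Hg$.

Let $\gamma=3/r$. Cube the inequality, take expectations, divide by $R^{n-1}$ and let $R\to\infty$. Lemma 1 gives
$$\int_{1/2}^1|Hg|^3(1+Dt^{P-1})^{\gamma-1}dt\lesssim\int_0^1|g|^3(1+Dt^{P-1})^{\gamma-1}dt.$$
In both cases $(P-1)(\gamma-1)=2$. Dividing by $D^{\gamma-1}$ and letting $D\to\infty$ yields
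$$\int_{1/2}^1|Hg|^3t^2\,dt\lesssim\int_0^1|g|^3t^2\,dt.$$
For $g=t^{-1}1_{[\delta,1/4]}$ this gives $\log^3\frac1{4\delta}\lesssim\log\frac1{4\delta}$, which fails as $\delta\to0$. ∎

Let $\gamma_N(s)=(1,s,\dots,s^N)$ and $0<\kappa<1$. Call nonempty sets $S_0,S_1\subset\mathbb R$ *$\kappa$-separated* if their distance is positive and both diameters are at most $\kappa\operatorname{dist}(S_0,S_1)$.

Define $h_\kappa(S)$ recursively. It is $-1$ for the empty set and at least $0$ otherwise. For $h\ge0$, it is at least $h+1$ exactly when $S$ has two $\kappa$-separated subsets with $h_\kappa\ge h$.

**Lemma 6.**

1. If $h_\kappa(S)=h<\infty$, then $\gamma_N(S)\in\mathcal L(h+1,O(1/\kappa))$ for every $N\ge1$.
2. If $h_\kappa(S)\ge PD$ and $N\ge2^{P-2}$, then $\gamma_N(S)$ contains a $P$-tree of depth $D$ and accuracy $O_P(\kappa)$.

*Proof.* (1) Assume $S\neq\emptyset$ and let $L=1+2/\kappa$. Consider the intervals $[c-\rho,c+\rho]$, $\rho>0$, whose intersection with $S$ has $h_\kappa=h$. Any two satisfy $|c-c'|\le L(\rho+\rho')$, since otherwise they would be $\kappa$-separated. So some $c^*$ lies in all the intervals $[c-L\rho,c+L\rho]$.

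Each set $\{s\in S:2^{k-1}<|s-c^*|\le2^k\}$ is then a union of $O(L)$ sets with $h_\kappa<h$. Use the basis given by $\lambda_j(\gamma_N(s))=(s-c^*)^j$, $0\le j\le N$. Every segment is covered by two of these dyadic sets. Now induct on $h$.

(2) Suppose $h_\kappa(S)\ge h+P$ with $h\ge0$. Split $S$ repeatedly into $\kappa$-separated subsets, to depth $P$, with $h_\kappa\ge h$ at the bottom. The *gap* of a node is the distance between its two children. Gaps decrease along branches.

Starting from the root, replace a node of largest gap by its two children, and do this $P-1$ times. Let $\delta$ be the last gap used. The resulting $P$ nodes have mutual distances at least $\delta$ and gaps at most $\delta$. Replace each by one of its children. We obtain sets $S_0,\dots,S_{P-1}$ with $h_\kappa\ge h$, mutual distances at least $\delta$, and diameters at most $\kappa\delta$.

Pick $s_i\in S_i$. Fix $i$, and list the indices $l\ne i$ by increasing $d_l=|s_l-s_i|$. Assign them the exponents $e_l=1,1,2,4,\dots$ in that order. These sum to $2^{P-2}$, and each is at least the sum of the earlier ones. Put
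$$q_i(s)=\prod_{l\ne i}\Big(\frac{s-s_l}{s_i-s_l}\Big)^{e_l}.$$
On $S_i$ we have $q_i=1+O_P(\kappa)$. On $S_j$ with $j\ne i$, the fraction with index $l$ has modulus at most

- $\kappa\delta/d_j$ if $l=j$;
- $3d_j/\delta$ if $l$ precedes $j$;
- $3$ if $l$ follows $j$.

Hence $q_i=O_P(\kappa)$ on $S_j$. Replace $q_0$ by $1-\sum_{i\ge1}q_i$. Polynomials of degree at most $N$ are linear functionals of $\gamma_N(s)$, so we have constructed the root of a $P$-tree, with denominator the polynomial $1$. Repeat inside each $S_i$. ∎

By Lemma 6 and Theorem B, $\gamma_N(S)$ is lacunary if and only if $h_\kappa(S)<\infty$ for some $\kappa$. This condition does not depend on $N$ and is invariant under bi-Lipschitz maps. When it fails, $\gamma_N(S)$ contains $P$-trees of every depth and accuracy, provided $N\ge2^{P-2}$.

**Proof of Theorem C(1).** Cut the circle into four equal arcs. After a rotation, each is parametrized by
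$$\theta(s)=\frac{(1-s^2,\,2s)}{1+s^2},\qquad|s|\le\tan\frac\pi8.$$
The slope of $\theta(s)$ is a bi-Lipschitz function of $s$. Also, $(1+s^2)(\theta(s),\pm1)$ is an invertible linear image of $\gamma_2(s)$. So $\Omega=\Theta\times\{\pm1\}$ is lacunary if $\Theta$ is, and otherwise it contains $3$-trees of every depth and accuracy.

The set $\Gamma_\Theta$ is the union of the two cones $\{\theta\cdot(\xi_1,\xi_2)\le\pm\xi_3\text{ for all }\theta\in\Theta\}$. Hence Theorem A applies when $\Theta$ is lacunary. Note that $(3,3/2)$ is admissible.

Near the point $(\theta,\mp1)$, the set $\Gamma_\Theta$ lies between the circular cone and its tangent half-space. So $(\theta,\pm1)$ is a regular normal. Proposition 5 now gives the converse. The statement about weights follows as in the Corollary.

**Proof of Theorem C(2).** Sufficiency follows from Theorem A and Lemma 6.

For necessity, let $s_0\in S$ and let $q$ be a polynomial with $q(s_0)\ne0$. Since $S$ is bounded, $q(s)+R(s-s_0)^2$ is nonnegative on $S$ for large $R$ exactly when $q(s_0)>0$. So $-\gamma_N(s_0)$ is a regular normal of $\Gamma_S^N$.

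If $\gamma_1(S)$ is not lacunary and $N\ge8$, these normals contain $5$-trees of every depth and accuracy. By Proposition 5 the operator is unbounded on $L^3(\ell^2)$. By the Marcinkiewicz–Zygmund theorem it is unbounded on $L^3$. ∎

## 7. Planar projections do not control the maximal operator

**Proposition 7.** There are absolute constants $K,b$ with the following property. For every $D$ and $\eta\in(0,1)$, some finite $\Omega\subset\mathbb R^3$ contains a $2$-tree of depth $D$ and accuracy $\eta$, while $\pi(\Omega)\setminus\{0\}\in\mathcal L(K,b)$ for every linear map $\pi:\mathbb R^3\to\mathbb R^2$.

By the proof of (c)⇒(d), the norms $\|M_\Omega\|_{p\to p}$ of these sets are unbounded for each $p<\infty$.

*Proof.* Index an increasing positive geometric sequence $s_k$ of ratio $4/\eta^2$ by the binary words of length $D$, in lexicographic order. Let $s_\tau$ be the geometric mean of the last $s_k$ with $\tau0\le k$ and the first with $\tau1\le k$. For small $\epsilon>0$ and any word $\sigma$, put
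$$\ell_\tau(s)=1-s/s_\tau,\qquad\Lambda_\sigma=\sum_{\tau1\le\sigma}\epsilon^{|\tau|}\ell_\tau,\qquad\omega_k=(1,s_k,\Lambda_k(s_k)).$$
Implied constants below may depend on $D$ and $\eta$, but not on $\epsilon$ or $\pi$.

Let $\mu$ be the first coordinate, and define $\varphi_{\tau,0}(1,s,y)=\epsilon^{-|\tau|}(\Lambda_{\tau1}(s)-y)$. At $\omega_k$ this equals $\ell_\tau(s_k)+O(\epsilon)$ if $\tau0\le k$, and $O(\epsilon)$ if $\tau1\le k$. In the first case $|\ell_\tau(s_k)-1|\le\eta/2$. So the $\omega_k$ form the required tree.

Call $S\subset\mathbb R$ *tame* if $\gamma_1(S)$ is lacunary with absolute constants. By the quantitative forms of Theorem B and Lemma 6, tameness is preserved by similarities and by $2$-bi-Lipschitz maps.

We may assume $\pi$ has rank two. After a linear change in $\mathbb R^2$, $\pi(\omega_k)$ is either $(1,s_k)$, for which the claim is clear, or $(\ell(s_k),(\Lambda_k-\Lambda)(s_k))$ with $\ell,\Lambda$ affine and $\ell\neq0$. Normalize $\ell$ and choose $\ell^\perp$ so that their coefficient vectors are orthonormal. Write $\Lambda_k-\Lambda=c_k\ell+\delta_k\ell^\perp$. We must show that the slopes
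$$p_k=c_k+\delta_kg_k,\qquad g_k=\ell^\perp(s_k)/\ell(s_k),$$
form a tame set.

After discarding one word, $|\ell(s_k)|\gtrsim1$. The $g_k$ are then $O(1)$, have mutual distances $\gtrsim1$, and form a tame set by linear invariance.

If $k,k'$ branch at $\tau$, then $\Lambda_k-\Lambda_{k'}=\pm\epsilon^{|\tau|}\ell_\tau+O(\epsilon^{|\tau|+1})$. The $\ell_\tau$ are pairwise nonproportional. Hence $|\delta_k-\delta_{k'}|\approx\epsilon^{|\tau|}$, except for at most one node $\tau^*$. Treating the words that begin with $\tau^*1$ separately from the rest, we may assume there is no exception.

Choose $k^*$ minimizing $|\delta_k|$, and put $\delta=|\delta_{k^*}|$. Let $G_j$ be the set of words branching from $k^*$ at a node of length $j$. On $G_j$ we have $|\delta_k|\gtrsim\epsilon^j$, while $(c_k,\delta_k)$ varies by $O(\epsilon^{j+1})$. For small $\epsilon$, the map $g_k\mapsto p_k$ on $G_j$ is therefore a similarity composed with a $2$-bi-Lipschitz map. So the slopes of each $G_j$ form a tame set.

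The same argument applies to the union of all $G_j$ with $\epsilon^j\le\epsilon^{1/3}\delta$. At most one $j$ satisfies $\epsilon^{1/3}\delta<\epsilon^j<\epsilon^{-1/3}\delta$. For the remaining $j$ we have $|p_k-c_{k^*}|\approx\epsilon^j$ on $G_j$, because $\ell_\tau(s_k)\ne0$. Each dyadic shell about $c_{k^*}$ thus contains slopes from at most one of these remaining groups, so their union is tame too. The whole set of slopes is a union of an absolutely bounded number of tame sets. ∎
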